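\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,algorithm}

\numberwithin{equation}{section}
\numberwithin{algorithm}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}

\title{A Nonlinear AMLI-cycle for Approximate Minimum Cuts\\ and Maximum Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct and analyze a nonlinear AMLI-cycle for the minimum $s$--$t$ cut problem on an undirected graph with $n$ vertices, $m$ edges, and arbitrary positive capacities. Under a two-level stability assumption, we show that the cycle converges uniformly with respect to the number of levels. We then show that a random hierarchy satisfying this assumption can be built quickly for every graph. As a result, a $(1+\eps)$-approximate minimum cut is computed in expected time $O(m\log n+\eps^{-2}n\log n)$. Averaging independent runs gives, for fixed $\eps$, a $(1-\eps)$-approximate maximum flow in expected time $O(m\log^2 n\log\log n)$. The best earlier bounds known to us for general graphs carry about nine logarithmic factors.
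\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a connected undirected graph with $n$ vertices, $m$ edges, and capacities $c_e>0$, and let $s,t\in V$ be distinct. We study the nonsmooth minimization problem
\begin{equation}\label{eq:model}
\OPT=\min\{\|x\|_c:\ x\in\R^V,\ x_s=1,\ x_t=0\},\qquad
\|x\|_c=\sum_{e=uv\in E}c_e|x_u-x_v|.
\end{equation}
The number $\OPT$ is both the capacity of a minimum $s$--$t$ cut and the value of a maximum $s$--$t$ flow. It can be computed exactly in time $m^{1+o(1)}$ for polynomially bounded integer capacities \cite{CKLPPS}.

Faster methods are available if a relative error $\eps$ is accepted. After the work of Christiano et al.\ \cite{CKMST} and M\k{a}dry \cite{Madry}, almost-linear time was reached by Sherman \cite{Sherman13} and by Kelner et al.\ \cite{KLOS}. Peng \cite{Peng} obtained the first bound of the form $m\log^{O(1)}n$, using the decomposition of \cite{RST}, and Sherman \cite{Sherman17} reduced the dependence on $\eps$ to $1/\eps$. The exponent of $\log n$ in \cite{Peng} is about forty. It was lowered by Li, Rao, and Wang \cite{LRW} and then, to about nine, by Fleischmann, Li, and Li \cite{FLL}. To our knowledge this is the best bound for sparse graphs, even if only the cut is wanted.

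For the quadratic analogue of \eqref{eq:model}, that is, for graph Laplacian systems, the overhead over linear time is at most a power of $\log\log n$ \cite{JS}. The authors of \cite{JS} suggest that approximate maximum flow might be accelerated as well. It has remained open whether cuts and flows can be approximated with a comparably small overhead, for instance a single logarithm. The difficulty is that the nearly linear methods above first compress all scales of the graph into one preconditioner, called a congestion approximator. The polylogarithmic quality of this preconditioner then multiplies the number of passes over the entire graph.

The algebraic multilevel iteration (AMLI) \cite{AV89} avoids the corresponding difficulty for linear systems by visiting coarse levels more often than fine ones. In its nonlinear version \cite{AV94,NV}, each coarse problem is treated by $\nu$ steps of an inner iteration that recursively calls the next level. Hu, Vassilevski, and Xu \cite{HVX} analyzed this cycle through energy comparisons, which do not require the cycle to be a linear operator. They showed that a two-level estimate gives uniform convergence once $\nu$ is large enough. The cost remains optimal as long as $\nu$ is smaller than the coarsening factor.

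We apply this idea to \eqref{eq:model}. Suppose that each level reduces the number of vertices by a factor $K$ and increases the total variation of any fixed function by a factor of at most $1+\beta$ in expectation. We define a nonlinear AMLI-cycle that converges uniformly, at a cost of $O(n)$ per cycle, whenever
\begin{equation}\label{eq:window}
4(1+\beta)^2\le \nu\le K/2 .
\end{equation}
We then prove that every graph has such a hierarchy with a constant $K$ and $\beta=O(K^{3/10}\log K)$, so that \eqref{eq:window} can be met. This gives the expected running times
\begin{align*}
&O(m\log n+\eps^{-2}n\log n) &&\text{for a $(1+\eps)$-approximate minimum cut,}\\
&O\big((m\log\log n+\eps^{-2}m+\eps^{-4}n)\log^2 n\big) &&\text{for a $(1-\eps)$-approximate maximum flow.}
\end{align*}
The gain is in the dependence on $n$. Our dependence on $\eps$ is worse than that of \cite{Sherman17}, and for cuts in dense graphs one may do better by sparsifying first \cite{BK,FHHP}. The hidden constants are very large, and we make no claim of practical efficiency.

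The closest earlier construction is the $j$-tree hierarchy of M\k{a}dry \cite{Madry}, which builds on the work of R\"acke \cite{Racke} and was recently made dynamic in \cite{GHKMZ}. We take from it the use of multiplicative weights over trees and the cutting of tree paths. Its loss per level is at least logarithmic in $n$, whereas ours depends on $K$ only. Our forests combine the sweep over scales of \cite{AKPW}, the exponential shifts of \cite{MPX}, and a sampling step reminiscent of \cite{BS}. The smoother is a multiplicative update with positive and negative weights \cite{KW,CMS}, analyzed in the manner of \cite{OP}. Sampled and block-wise versions of such updates appear in \cite{GK,DL}.

Section~2 defines the cycle, estimates its cost, and states the stability assumption. Section~3 contains a comparison theorem and the uniform convergence result. The assumption is verified for all graphs in section~4, and the two running times are derived in section~5.

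\section{Preliminaries}
Parallel edges are merged by adding their capacities, so that $\log m=O(\log n)$. We work on a real RAM with unit-cost arithmetic, elementary functions, rounding, and uniform random numbers. For $S\subset V$, we write $\partial S$ for the set of edges leaving $S$ and $\mathbf 1_S$ for the indicator of $S$. The sum of the entries of a vector $a$ over a set $X$ is denoted by $a(X)$.

Fix an orientation of each edge. A flow $f\in\R^E$ has congestion $\max_e|f_e|/c_e$, and its divergence is defined by $(\dv f)^Tz=\sum_{e=uv}f_e(z_u-z_v)$. With $x\in\R^V$ we associate the flow $f(x)_e=c_e\sign(x_u-x_v)$, which has congestion at most one and satisfies
\begin{equation}\label{eq:subgrad}
(\dv f(x))^Tz\le\|z\|_c\quad\text{for all } z,\qquad (\dv f(x))^Tx=\|x\|_c .
\end{equation}
A \emph{demand} is a vector $b\in\R^V$ with $b(V)=0$. We put
\[
\opt(b)=\max_{\emptyset\ne S\subsetneq V}|b(S)|/c(\partial S).
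\]
By the max-flow min-cut theorem, this norm is the least congestion of a flow with divergence $b$. In particular, $b^Tx\le\opt(b)\|x\|_c$.

\subsection{Multilevel hierarchy}
In a \emph{rooted forest}, each tree has exactly one root. For an edge $g$ of such a forest, $S_g$ denotes the set of vertices below $g$, and $D_g=c(\partial S_g)$. We write $\Delta_gx$ for the value of $x$ at the lower end of $g$ minus its value at the upper end.

Let $R\subset V$ consist of one or two vertices, and put $G_0=G$ and $V_0=V$. On level $l$ we choose a rooted spanning forest $F_l$ of $G_l$ whose root set $V_{l+1}$ contains $R$. The graph $G_{l+1}$ is obtained by contracting each tree to its root, deleting loops, and merging parallel edges. The process ends when $V_L=R$. Thus level $0$ is the finest. We require, for constants $K\ge2$ and $h$, that
\begin{equation}\label{eq:coarsening}
|V_{l+1}\setminus R|\le |V_l\setminus R|/K,\qquad\text{every root path in $F_l$ has at most $h$ edges.}
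\end{equation}
Then $L=O(\log n)$.

Let $\pi_l:V\to V_l$ be the composite contraction. For $g\in F_l$ we identify $S_g$ with its preimage under $\pi_l$. This does not change $D_g$, and $D_g>0$ because $G$ is connected. We fix boundary values on $R$ and call $x\in\R^V$ \emph{admissible} if it takes these values. Summing differences along root paths, we see that the admissible functions are parametrized by
\begin{equation}\label{eq:coords}
x=x^0+\sum_{l<L}\sum_{g\in F_l}\frac{y_g(x)}{D_g}\,\mathbf 1_{S_g},\qquad y_g(x)=D_g\,\Delta_gx,
\end{equation}
where $x^0_u$ is the boundary value at $\pi_L(u)$. The sum has fewer than $n$ terms.

\subsection{Nonlinear smoother}
Let $b$ be a demand with $\opt(b)\le1$. For problem \eqref{eq:model} we will take $b=0$. In the coordinates \eqref{eq:coords}, a subgradient of $\|x\|_c-b^Tx$ is given by
\begin{equation}\label{eq:gamma}
\gamma_g(x)=(\dv f(x)-b)(S_g)/D_g .
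\end{equation}
The method has parameters $\mu>0$, $\Lambda\ge1$, $0<\eta\le1/4$, and an integer $\nu\ge1$. We put
\[
T=\lceil\Lambda/\eta^2\rceil,\qquad T_l=T\nu^l,\qquad \eta_l=\eta\,\nu^{-l/2}.
\]
Each forest edge $g$ carries two weights $p_g^+$ and $p_g^-$, both initially equal to $\mu$. The \emph{current iterate} is the admissible function with coordinates $y_g=p_g^+-p_g^-$.

\begin{algorithm}[htbp]
\caption{Smoothing step on level $l$ at an admissible $x$}\label{alg:smooth}
For each $g\in F_l$:
\begin{enumerate}
\item[] \textbf{Sampling:} Draw an edge $e=uv$ of $G$ with $u\in S_g$, $v\notin S_g$, with probability $c_e/D_g$. Put $\hat\gamma_g=\sign(x_u-x_v)-b(S_g)/D_g$.
\item[] \textbf{Update:} $p_g^+\leftarrow p_g^+(1-\eta_l\hat\gamma_g)$ and $p_g^-\leftarrow p_g^-(1+\eta_l\hat\gamma_g)$.
\end{enumerate}
\end{algorithm}

In Algorithm~\ref{alg:smooth} we have $|\hat\gamma_g|\le2$, so the weights stay positive. The mean of $\hat\gamma_g$ is $\gamma_g(x)$.

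\subsection{Nonlinear AMLI-cycle}
The cycle $\mathcal C_l$ is defined recursively in Algorithm~\ref{alg:cycle}. A call of $\mathcal C_l$ changes only the weights on levels $l,\dots,L-1$ and returns an admissible function.

\begin{algorithm}[htbp]
\caption{Nonlinear AMLI-cycle: $\mathcal C_l$}\label{alg:cycle}
The cycle $\mathcal C_L$ returns the current iterate. For $l<L$, the cycle $\mathcal C_l$ consists of:
\begin{enumerate}
\item[] \textbf{Coarse-grid correction:} Call $\mathcal C_{l+1}$ $\nu$ times in succession.
\item[] \textbf{Selection:} Let $x$ be one of the $\nu$ returned functions, chosen uniformly at random.
\item[] \textbf{Post-smoothing:} Apply Algorithm~\ref{alg:smooth} on level $l$ at $x$, and return $x$.
\end{enumerate}
\end{algorithm}

A \emph{run} consists of $T$ successive calls of $\mathcal C_0$. Its output $\hat x$ is one of the $T$ returned functions, chosen uniformly at random. During a run, $\mathcal C_l$ is called $T_l$ times.

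\subsection{Cost of the cycle}
By \eqref{eq:coarsening}, an edge of $G$ leaves $S_g$ for at most $2h$ edges $g\in F_l$. Hence all the lists $\partial S_g$ on one level can be built in time $O(hm)$, together with alias tables \cite{Walker} that allow sampling in constant time. The setup therefore costs $O(m\log n)$.

A call of $\mathcal C_l$ only needs to return the restriction of $x$ to $V_l$. On entry, each call of $\mathcal C_j$ computes for all $v\in V_j$ the offset $o_j(v)$, which is the sum of $y_g/D_g$ along the root path of $v$ in $F_j$. These offsets remain valid throughout its coarse-grid correction. On level $l$, the restriction to $V_l$ is obtained from the restriction to $V_{l+1}$ by adding $o_l$. Any other value is given by
\[
x_u=x_{\pi_l(u)}+\sum_{j<l}o_j(\pi_j(u)).
\]
Apart from its recursive calls, $\mathcal C_l$ thus takes time $O((l+1)n/K^l)$ for $l<L$. If $\nu\le K/2$, a run costs
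\begin{equation}\label{eq:cost}
O\Big(Tn\sum_{l\ge0}(l+1)(\nu/K)^l\Big)=O(Tn).
\end{equation}

\subsection{Assumption}
Our hierarchy will be random, and we impose one condition that involves a single level at a time.

\begin{assumption}[Stability]\label{as:stable}
There is a constant $\beta\ge1$ such that, conditionally on $F_0,\dots,F_{l-1}$, every edge $e$ of $G_l$ satisfies
\[
\E\big[D_e\,\mathbf 1_{\{e\in F_l\}}\big]\le\beta c_e .
\]
Here $c_e$ is the capacity in $G_l$, and the expression in brackets is zero if $e\notin F_l$.
\end{assumption}

\section{Convergence Analysis}
We first compare the output of a run with an arbitrary admissible function on a fixed hierarchy. We then average over the hierarchy. Two lemmas are needed, one on the selection step and one on the smoother.

\begin{lemma}\label{lem:select}
Fix the hierarchy, and let $x^{l,i}$ be the function returned by the $i$th call of $\mathcal C_l$. For every measurable $\phi$ and every $l$,
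\[
\E\,\phi(\hat x)=\frac1{T_l}\,\E\sum_{i=1}^{T_l}\phi(x^{l,i}).
\]
\end{lemma}
\begin{proof}
On a fixed hierarchy a run has finitely many outcomes, so the expectations exist. For $l=0$ the identity is the definition of $\hat x$. Given the history up to the selection step of the $i$th call of $\mathcal C_l$, the mean of $\phi(x^{l,i})$ is the average of $\phi$ over the $\nu$ functions returned by its subcalls. Summing over $i$, we get
\[
\E\sum_i\phi(x^{l,i})=\nu^{-1}\,\E\sum_i\phi(x^{l+1,i}),
\]
and the result follows by induction.
\end{proof}

The next lemma takes the place of the minimization property of the inner conjugate gradient iteration in \cite{HVX}.

\begin{lemma}\label{lem:smooth}
Let $g\in F_l$. Let $\hat\gamma_i$ be the estimate used in the $i$th update of $g$, and let $y_i$ be the value of $y_g$ just before that update. Then, for every $a\in\R$ with $|a|\le\mu e^\Lambda$,
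\[
\frac1{T_l}\sum_{i=1}^{T_l}\hat\gamma_i(y_i-a)\le 2\mu\eta+5\eta_l|a| .
\]
\end{lemma}
\begin{proof}
The $i$th update changes $p_g^++p_g^-$ by exactly $-\eta_l\hat\gamma_iy_i$. If $P$ denotes the final value of this sum, then
\[
\eta_l\sum_i\hat\gamma_iy_i=2\mu-P .
\]
Put $\Gamma=\sum_i\hat\gamma_i$. We have $|\eta_l\hat\gamma_i|\le1/2$, and $\ln(1+\xi)\ge\xi-\xi^2$ for $|\xi|\le1/2$. Hence one of the two final weights is at least $\mu e^{w}$, where $w=\eta_l|\Gamma|-4\eta_l^2T_l$. Therefore
\[
P\ge\mu e^w\ge|a|\,e^{w-\Lambda}\ge|a|(w-\Lambda).
\]
Combining the last two displays with $-a\Gamma\le|a||\Gamma|$ gives
\[
\eta_l\sum_i\hat\gamma_i(y_i-a)\le2\mu+|a|\,(4\eta_l^2T_l+\Lambda).
\]
We divide by $\eta_lT_l$. The claim follows because $\eta_l^2T_l=\eta^2T\ge\Lambda\ge1$ and $\eta_l\le\eta$.
\end{proof}

\subsection{Comparison Result Without Assumption~\ref{as:stable}}
The following estimate holds on any hierarchy.

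\begin{theorem}\label{thm:compare}
Let $z$ be admissible, with $|y_g(z)|\le\mu e^\Lambda$ for all $g$. Then the output of a run satisfies
\begin{equation}\label{eq:compare}
\E\,(\dv f(\hat x)-b)^T(\hat x-z)\le2n\mu\eta+5\eta\sum_{l<L}\nu^{-l/2}\sum_{g\in F_l}|y_g(z)| .
\end{equation}
\end{theorem}
\begin{proof}
For $g\in F_l$ put $\phi_g(x)=\gamma_g(x)\,(y_g(x)-y_g(z))$. By \eqref{eq:coords} and \eqref{eq:gamma},
\[
(\dv f(x)-b)^T(x-z)=\sum_{l<L}\sum_{g\in F_l}\phi_g(x)
\]
for every admissible $x$.

The weights of $g$ do not change during the coarse-grid correction of $\mathcal C_l$. In the notation of Lemma~\ref{lem:smooth}, we thus have $y_i=y_g(x^{l,i})$. Moreover, the conditional mean of $\hat\gamma_i$, given the history up to the $i$th smoothing step on level $l$, is $\gamma_g(x^{l,i})$. Lemmas~\ref{lem:select} and~\ref{lem:smooth} now give
\[
\E\,\phi_g(\hat x)=\frac1{T_l}\,\E\sum_i\hat\gamma_i\,(y_i-y_g(z))\le2\mu\eta+5\eta_l|y_g(z)| .
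\]
Summing over $g$ proves \eqref{eq:compare}.
\end{proof}

\subsection{Uniform Convergence under Assumption~\ref{as:stable}}
In \eqref{eq:compare}, level $l$ is discounted by $\nu^{-l/2}$. We now show that this discount absorbs the loss accumulated by coarsening.

\begin{theorem}\label{thm:uniform}
Let Assumption~\ref{as:stable} hold, and let $\nu\ge4(1+\beta)^2$. Let $z$ be an admissible function that does not depend on the hierarchy, with $c(E)(\max z-\min z)\le\mu e^\Lambda$. Then
\begin{equation}\label{eq:uniform}
\E\,(\dv f(\hat x)-b)^T(\hat x-z)\le2n\mu\eta+10\beta\eta\,\|z\|_c ,
\end{equation}
where the expectation is over the hierarchy and the run.
\end{theorem}
\begin{proof}
Let $N_l$ be the total variation in $G_l$ of the restriction of $z$ to $V_l$, and let $Y_l=\sum_{g\in F_l}|y_g(z)|$. Assumption~\ref{as:stable} gives $\E Y_l\le\beta\,\E N_l$.

Consider an edge $uv$ of $G_l$ whose ends lie in different trees, with roots $u'$ and $v'$. Then $|z_{u'}-z_{v'}|$ is at most $|z_u-z_v|$ plus the sum of $|\Delta_gz|$ over the two root paths. For each $g$ on these paths, the edge $uv$ leaves $S_g$. Multiplying by the capacity and summing over the edges, we obtain $N_{l+1}\le N_l+Y_l$. Hence
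\[
\E Y_l\le\beta(1+\beta)^l\|z\|_c,\qquad \sum_l\nu^{-l/2}\,\E Y_l\le2\beta\|z\|_c .
\]
Since $D_g\le c(E)$, Theorem~\ref{thm:compare} applies on every hierarchy, and \eqref{eq:uniform} follows.
\end{proof}

\begin{remark}
The two sides of \eqref{eq:window} play the same roles as the two conditions on the number of inner steps in \cite{HVX}. The lower bound gives uniform convergence, and the upper bound gives the cost \eqref{eq:cost}. For $\nu=1$ the same proof loses a factor $(1+\beta)^L$, which is a power of $n$.
\end{remark}

\section{Verification of the Stability Assumption}
In this section we construct one level of the hierarchy. The first three lemmas are used for graphs with a bounded number of edges per vertex. Theorem~\ref{thm:level} removes this restriction. Throughout, $k$ is a sufficiently large constant integer, and the constants in running times may depend on it.

\subsection{Forests with Short Paths}
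For a rooted spanning forest $F$ and an edge $e$ of the underlying graph, put $P_e=\{g\in F:\ e\in\partial S_g\}$. If the ends of $e$ lie in one tree, this is the tree path between them. Otherwise it is the union of their root paths. For any edge lengths $\ell$,
\begin{equation}\label{eq:double}
\sum_{g\in F}\ell_gD_g=\sum_ec_e\,\ell(P_e).
\end{equation}

\begin{lemma}\label{lem:short}
Let $H$ be a graph with $M$ edges and positive lengths $\ell$, and let $Z$ be a vertex set that meets every component of $H$. In time $O(|V(H)|+M\log(M+1))$ one can sample a rooted spanning forest of $H$ with root set $Z'\supset Z$ such that
\[
\E|Z'\setminus Z|\le62M/k,\qquad \E\,\ell(P_e)\le k^{1/10}\ell_e\quad\text{for every edge } e .
\]
\end{lemma}
\begin{proof}
Put $J=30$, $\sigma=k^{-1/J}/4$, $r=\lceil\sigma^{-1}\ln k\rceil$, and $\rho=4r+1$. An edge has \emph{class} $i$ if $\rho^{i-1}<\ell_e\le\rho^i$.

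We grow a forest whose trees are either rooted or \emph{free}. Initially all trees are single vertices, and those in $Z$ are rooted. An edge is \emph{settled} if its ends lie in one tree, or if both lie in rooted trees. We perform a step for each integer $i$ in increasing order. The \emph{active} edges of step $i$ are the unsettled edges of classes $i-J+1,\dots,i$. Steps without active edges are skipped.

\emph{Step $i$.} Form an auxiliary graph whose edges are the active edges. Its nodes are the free trees met by these edges, together with one ground node that represents all rooted trees. Let $\dist$ be the hop distance in this graph.

Each free node $a$ draws an independent exponential variable $\delta_a$ of rate $\sigma$ and receives the shift $s_a=\min(\delta_a,r)$. The ground node receives the shift $r$. Put
\[
\val(u)=\max_a\,(s_a-\dist(u,a))\in[0,r].
\]
Call $u$ a \emph{center} if $\val(u)=s_u$. The ground node is a center. Every other node $u$ that is not a center has a neighbor of value $\val(u)+1$, and we add an active edge to such a neighbor to the forest. Following these edges from $u$, we reach in at most $r$ hops a center that attains the maximum in $\val(u)$. We call it the center of $u$. No cycle is created, and no two rooted trees are joined.

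Next, every tree whose center $a$ is a free node with $\delta_a\ge r$ is given an arbitrary root. Finally, for every edge of class $i-J+1$ that is still unsettled, we give roots to the free trees at its ends. We call this last operation \emph{forcing}.

At the end all edges are settled. A free tree would then span a component of $H$, which is impossible because each component meets $Z$. So the result is a rooted spanning forest. Each edge is active in at most $J$ steps, and the values are found by $r$ rounds of relaxation. Sorting the edges and maintaining the trees by a union--find structure gives the stated time.

\emph{Probability of remaining unsettled.} We claim that, conditionally on the earlier steps, an active edge is still unsettled before forcing with probability at most $4\sigma=k^{-1/J}$. Let $u$ and $v$ be its end nodes. If it is unsettled, then one of them, say $u$, has a free center $a$ with $\delta_a<r$, and $a$ is not the center of $v$. The number
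\[
\theta_a=\dist(u,a)+\max_{a'\ne a}\,(s_{a'}-\dist(u,a'))
\]
does not depend on $\delta_a$. Since $a$ attains the maximum for $u$, we have $\theta_a\le\delta_a$. If $\delta_a>\theta_a+2$, then $a$ is the only node that attains the maximum for $v$, which is excluded. Hence $\theta_a\le\delta_a\le\theta_a+2$ and $\theta_a<r$.

By memorylessness, this event has probability at most $2\sigma\Pr(\theta_a<\delta_a,\ \theta_a<r)$. On the latter event, $a$ is the only node that attains the maximum for $u$. These events are therefore disjoint for different $a$. Summing over $a$ and over the two ends proves the claim.

\emph{Number of roots.} At most $2JM$ variables $\delta_a$ are drawn, and each is at least $r$ with probability $e^{-\sigma r}\le1/k$. By the claim, an edge causes forcing with probability at most $1/k$, and it then creates at most two roots. Thus $\E|Z'\setminus Z|\le(2J+2)M/k=62M/k$.

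\emph{Path lengths.} We show by induction that, before step $i$, free trees have $\ell$-diameter at most $\rho^i$ and rooted trees have $\ell$-depth at most $\rho^i$. A path in a tree with a free center crosses at most $2r+1$ old trees and $2r$ active edges, so its length is at most $\rho^{i+1}$. A root path in an enlarged rooted tree has length at most $(2r+1)\rho^i$. This completes the induction.

The set $P_e$ does not change once $e$ is settled. If $e$ has class $i$ and is settled by the end of step $i+j$, then $\ell(P_e)\le2\rho^{i+j+1}\le2\rho^{j+2}\ell_e$. For $0\le j<J$, the edge is unsettled at the beginning of step $i+j$ with probability at most $k^{-j/J}$. Since $\rho=O(k^{1/J}\ln k)$, we conclude that
\[
\frac{\E\,\ell(P_e)}{\ell_e}\le\sum_{j=0}^{J-1}2\rho^{j+2}k^{-j/J}=O\big(k^{1/15}(\ln k)^{31}\big).
\]
This is at most $k^{1/10}$ for large $k$.
\end{proof}

\subsection{Forests with Small Loads}
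The next lemma adds roots to a forest at little cost. It is the path-cutting argument of \cite{Madry}.

\begin{lemma}\label{lem:portal}
Let $F$ be a rooted spanning forest of a graph with capacities $c$, and let $Y$ be a set of vertices. There is a rooted spanning forest $F'\subset F$ whose roots include $Y$ and the roots of $F$, and which has at most $2|Y|$ more roots than $F$. Its descendant sets $S'_g$ satisfy
\[
c(\partial S'_g)\le2c(\partial S_g)\qquad\text{for all } g\in F'.
\]
Given the numbers $c(\partial S_g)$, it can be found in linear time.
\end{lemma}
\begin{proof}
Let the \emph{terminals} be the roots of $F$, the vertices of $Y$, and the lowest common ancestors of pairs of vertices of $Y$ in the same tree. At most $2|Y|$ terminals are not roots of $F$. The path from such a terminal to its nearest terminal ancestor is called a segment.

If $S_g$ contains a terminal, then it contains a unique highest one, and $g$ lies on exactly one segment. Otherwise $g$ lies on none. From each segment we delete an edge $g'$ that minimizes $c(\partial S_{g'})$. Each remaining tree contains exactly one terminal, which becomes its root.

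If $g\in F'$ lies on no segment, then $S'_g=S_g$. If it lies on the segment from which $g'$ was deleted, then $S'_g$ is the symmetric difference of $S_g$ and $S_{g'}$. In that case $c(\partial S'_g)\le c(\partial S_g)+c(\partial S_{g'})\le2c(\partial S_g)$.
\end{proof}

We now convert short paths into small loads by multiplicative weights. Only a constant number of rounds is needed, because the few edges that remain overloaded are removed with Lemma~\ref{lem:portal}.

\begin{lemma}\label{lem:load}
Let $H$ be a graph with $M$ edges and capacities $c$, and let $Z$ meet every component of $H$. In expected time $O(|V(H)|+M\log(M+1))$ one can sample a rooted spanning forest $F$ of $H$ with the following properties. Its roots include $Z$, it has at most $312M/k$ other roots, and its root paths have at most $2k$ edges. Moreover,
\[
\E\big[D_e\,\mathbf 1_{\{e\in F\}}\big]\le8k^{1/10}(\ln k)\,c_e\qquad\text{for every edge } e .
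\]
\end{lemma}
\begin{proof}
Put $\alpha=4k^{1/10}$, $W=\alpha k$, and $w^1_e=1$ for all $e$. In round $j=1,\dots,k$, we apply Lemma~\ref{lem:short} with the lengths $w^j_e/c_e$ and obtain a forest $F^j$. Put $\chi^j_e=D_e/c_e$ for $e\in F^j$, and $\chi^j_e=0$ otherwise. These numbers are computed with lowest common ancestor queries.

By \eqref{eq:double} and Markov's inequality, with probability at least $1/2$ the forest has at most $248M/k$ roots outside $Z$ and satisfies
\begin{equation}\label{eq:round}
\sum_ew^j_e\chi^j_e\le\alpha\sum_ew^j_e .
\end{equation}
We resample until both conditions hold, and then put
\[
w^{j+1}_e=w^j_e\exp\big(\min(\chi^j_e,W)/W\big).
\]
Since $\exp(\xi)\le1+2\xi$ on $[0,1]$, each round multiplies $\sum_ew_e$ by at most $1+2/k$. This sum therefore never exceeds $7.5M$.

Choose $j$ uniformly from $\{1,\dots,k\}$, and mark three groups of edges of $F^j$.
\begin{enumerate}
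\item The edges with $w^{k+1}_e>k$. There are at most $7.5M/k$ of them.
\item The edges with $\chi^j_e>W$. By \eqref{eq:round} and $w^j_e\ge1$, there are at most $7.5M/k$ of them.
\item The edges whose depth, counted in hops, lies in the least frequent residue class modulo $k$. There are at most $M/k$ of them.
\end{enumerate}
Apply Lemma~\ref{lem:portal} with $Y$ equal to the set of ends of the marked edges. The resulting forest $F$ has at most $(248+64)M/k$ roots outside $Z$. It contains no marked edge, since both ends of such an edge are roots. By the third group, its paths have at most $2k$ edges.

It remains to bound the loads, for which we condition on $F^1,\dots,F^k$. If $w^{k+1}_e>k$, then $e$ is never in $F$. Otherwise $\sum_j\min(\chi^j_e,W)\le W\ln k$. If $e\in F$, then $\chi^j_e\le W$, and its load in $F$ is at most $2\chi^j_ec_e$ by Lemma~\ref{lem:portal}. The mean over $j$ is thus at most $2c_e(W\ln k)/k=2\alpha(\ln k)c_e$.
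\end{proof}

\subsection{General Graphs}
Lemma~\ref{lem:load} bounds the number of roots in terms of the number of edges, whereas \eqref{eq:coarsening} refers to the number of vertices. We close this gap by replacing the light edges at each vertex with a single edge to a sampled root.

\begin{theorem}\label{thm:level}
For every sufficiently large constant $K$, there are constants $h$ and $\beta=O(K^{3/10}\log K)$ with the following property. For every connected graph $G$ and every choice of $R$, a hierarchy satisfying \eqref{eq:coarsening} and Assumption~\ref{as:stable} can be sampled in expected time $O(m\log n)$.
\end{theorem}
\begin{proof}
We describe one level. Let $c$ denote the capacities of the simple graph $G_l$, and let $N=|V_l\setminus R|$. Put
\[
q=1/(8K),\qquad \tau=256K^2,\qquad k=624K(\tau+1).
\]
Each vertex $u\notin R$ calls its $\tau$ edges of largest capacity \emph{heavy}, or all of its edges if it has at most $\tau$. Let $d_u$ be the total capacity of its other edges.

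If $d_u>0$, let $\bar c_u$ be the smallest capacity of a heavy edge of $u$, and define
\[
\psi_u(e)=\frac{\min(c_e,\bar c_u)}{\tau\bar c_u+d_u}\qquad\text{for the edges $e$ at $u$.}
\]
This is a probability distribution with $\psi_u(e)\le1/\tau$ and $\psi_u(e)\le c_e/d_u$.

Let $Z_0$ contain each vertex independently with probability $q$, and let $X_u$ be the $\psi_u$-mass of the edges from $u$ to $Z_0$. The neighbors of $u$ are distinct, so $X_u$ has mean $q$ and variance at most $q/\tau$. We say that $u$ \emph{fails} if $X_u<q/2$. By Chebyshev's inequality this has probability at most $4/(q\tau)=q$.

A vertex $u$ with $d_u>0$ that does not fail \emph{chooses} one edge $e$ from $u$ to $Z_0$, with probability $\psi_u(e)/X_u$. The overall probability that $u$ chooses a given edge $e$ is at most
\[
q\cdot\frac{\psi_u(e)}{q/2}\le\frac{2c_e}{d_u}.
\]

Let $Z$ consist of $R$, $Z_0$, and the failed vertices. Let $H$ consist of the edges that are heavy for some vertex and the chosen edges. The capacity $c^*_e$ in $H$ is the sum of $c_e$, if $e$ is heavy for some vertex, and of $d_u$ for each end $u$ that chose $e$. For edges outside $H$ we put $c^*_e=0$. Then $H$ has at most $(\tau+1)N$ edges, and
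\[
\E c^*_e\le5c_e,\qquad \E|Z\setminus R|\le2qN=N/(4K).
\]
We resample until $|Z\setminus R|\le N/(2K)$. This event has probability at least $1/2$, so that afterwards $\E c^*_e\le10c_e$.

We claim that
\begin{equation}\label{eq:dominate}
c(\partial S)\le c^*(\partial S)\qquad\text{whenever } S\cap Z=\emptyset .
\end{equation}
Indeed, an edge that leaves $S$ at $u\in S$ is either heavy for $u$ or is counted in $d_u$. If $d_u>0$, then $u$ did not fail. The edge that it chose ends in $Z_0$, so it leaves $S$ and contributes $d_u$ to $c^*(\partial S)$. This proves \eqref{eq:dominate}. Since $G_l$ is connected, \eqref{eq:dominate} also shows that $Z$ meets every component of $H$.

Now let $F_l$ be the forest given by Lemma~\ref{lem:load} for $H$, $c^*$, and $Z$. The number of its roots outside $R$ is at most $N/(2K)+312(\tau+1)N/k=N/K$. Thus \eqref{eq:coarsening} holds with $h=2k$. The sets $S_g$ contain no root, so \eqref{eq:dominate} applies to them. Assumption~\ref{as:stable} therefore holds with
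\[
\beta=80k^{1/10}\ln k=O(K^{3/10}\log K).
\]

Contracting the forest, merging parallel edges by radix sort, and finding the heavy edges take time $O(m)$. Lemma~\ref{lem:load} takes expected time $O(N\log(N+1))$. There are $O(\log n)$ levels and $N$ decreases geometrically, which gives the stated time.
\end{proof}

From now on, we fix an integer $K$ so large that $\nu=\lceil4(1+\beta)^2\rceil$ satisfies \eqref{eq:window}. This is possible because $\beta^2=O(K^{3/5}\log^2K)$. The numbers $K$, $h$, $\beta$, and $\nu$ are then absolute constants.

\section{Application to Minimum Cuts and Maximum Flows}
Let $\lambda$ be the maximum, over all $s$--$t$ paths, of the smallest capacity on the path. It is obtained from a maximum spanning tree, and $\lambda\le\OPT\le m\lambda$. We first lower all capacities larger than $3m\lambda$ to $3m\lambda$. This changes neither $\OPT$ nor the capacity of any cut whose new capacity is at most $2\OPT$. Flows that are feasible for the new capacities are feasible for the old ones.

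\subsection{Minimum Cuts}
\begin{theorem}\label{thm:cut}
Let $0<\eps\le1$. In expected time $O(m\log n+\eps^{-2}n\log n)$ one can compute an $s$--$t$ cut whose capacity is at most $(1+\eps)\OPT$ with probability at least $1/2$.
\end{theorem}
\begin{proof}
Take $R=\{s,t\}$ with boundary values $1$ and $0$, and put
\[
b=0,\qquad\mu=\lambda/n,\qquad\Lambda=\ln(3m^2n),\qquad\eta=\eps/(24\beta).
\]
Sample a hierarchy and perform one run. Let $z$ be the indicator of a fixed minimum cut. Since $c(E)\le3m^2\lambda=\mu e^\Lambda$, Theorem~\ref{thm:uniform} applies. Together with \eqref{eq:subgrad}, it gives
\[
\E\|\hat x\|_c-\OPT\le\E\,(\dv f(\hat x))^T(\hat x-z)\le(2+10\beta)\eta\,\OPT\le\tfrac{\eps}{2}\,\OPT .
\]
We always have $\|\hat x\|_c\ge\OPT$. By Markov's inequality, $\|\hat x\|_c\le(1+\eps)\OPT$ with probability at least $1/2$.

Each set $\{u:\hat x_u>\theta\}$ with $0\le\theta<1$ is an $s$--$t$ cut, and the mean of their capacities over $\theta$ is at most $\|\hat x\|_c$. We return the best of them, which is found by sorting. The running time follows from Theorem~\ref{thm:level} and \eqref{eq:cost}, because $T=O(\eps^{-2}\log n)$.
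\end{proof}

\subsection{Maximum Flows}
Theorem~\ref{thm:uniform} concerns one fixed function $z$, whereas a flow has to respect all cuts at once. However, the \emph{mean} of $f(\hat x)$ is a deterministic flow, so it can be tested against each cut separately. The mean can in turn be estimated by sampling, because $f(\hat x)$ is bounded on every edge.

In the next three statements the graph is connected, with $n'\le n$ vertices and $m'$ edges. The ratio $U$ of its largest to its smallest capacity is assumed to be $n^{O(1)}$. We are given a demand $b$ and a number $\omega\ge\opt(b)$.

\begin{lemma}\label{lem:flow}
Let $0<\delta<1$. In expected time $O(\delta^{-2}(m'+\delta^{-2}n')\log^2n)$ one can compute a flow $f$ of congestion at most $\omega$ such that $\opt(b-\dv f)\le\delta\omega$ with probability at least $1-n^{-10}$.
\end{lemma}
\begin{proof}
By scaling we may assume that $\omega=1$. Let $R$ be a single vertex with boundary value $0$, and put
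\[
\mu=1/n',\qquad\Lambda=\ln(3n'm'U),\qquad\eta=\delta/(24\beta).
\]
Let $\bar f=\E f(\hat x)$, the expectation being over the hierarchy and the run. For every $x$ we have $(\dv f(x)-b)^Tx=\|x\|_c-b^Tx\ge0$.

Let $S$ be a nonempty set disjoint from $R$. The functions $z=\pm\mathbf 1_S/c(\partial S)$ satisfy the hypothesis of Theorem~\ref{thm:uniform}, and $\|z\|_c=1$. Hence
\[
|(b-\dv\bar f)(S)|\le(2+10\beta)\eta\,c(\partial S)\le\tfrac\delta2\,c(\partial S).
\]
Every cut has a side that is disjoint from $R$, so $\opt(b-\dv\bar f)\le\delta/2$.

Let $f$ be the average of $O(\delta^{-2}\log n)$ independent copies of $f(\hat x)$, each computed with its own hierarchy. Then $f$ has congestion at most one. By Hoeffding's inequality and a union bound, with probability at least $1-n^{-10}$ we have $|f_e-\bar f_e|\le\delta c_e/2$ for all $e$. In that case $\opt(b-\dv f)\le\delta$. Each copy costs $O((m'+\delta^{-2}n')\log n)$ in expectation.
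\end{proof}

As in \cite{Sherman13}, we remove the residual demand by repetition. A \emph{halving step} is an application of Lemma~\ref{lem:flow} with $\delta=1/2$, after which $b$ is replaced by the residual and $\omega$ by $\omega/2$. If an earlier step has failed, the hypothesis $\opt(b)\le\omega$ may be false. We abort if some $|b(S_g)|$ exceeds $\omega D_g$, and the bounds on the running time hold in either case.

\begin{corollary}\label{cor:three}
In expected time $O(m'\log^3n)$ one can compute a flow that, with probability at least $1-n^{-8}$, has divergence $b$ and congestion at most $3\omega$.
\end{corollary}
\begin{proof}
We perform $\lceil\log_2m'\rceil$ halving steps. Their flows have total congestion at most $2\omega$, and the residual $b'$ satisfies $\opt(b')\le\omega/m'$. We route $b'$ along a maximum spanning tree. A tree edge $g$ has the largest capacity in $\partial S_g$, so it carries $|b'(S_g)|\le\opt(b')\,m'c_g\le\omega c_g$.
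\end{proof}

Most of these halving steps can be avoided with the ultrasparsifiers of \cite{KMP}, which were used for flows in \cite{Peng}. We need two known results.

\begin{enumerate}
\item[(A)] \cite{AN} In time $O(m'\log n\log\log n)$ one can find a spanning tree whose total stretch $\sum_e\mathrm{st}_e$ is $O(m'\log n\log\log n)$. Here $\mathrm{st}_e=c_e\sum_g1/c_g$, the sum being over the tree path between the ends of $e$.
\item[(B)] \cite{SS,Tropp} There is a constant $C\ge1$ with the following property. Regard the capacities as conductances, and let $r_e$ be the effective resistance of $e$. Keep each edge independently with a probability $q_e\ge\min(1,Cc_er_e\log n)$, and give it the capacity $c_e/q_e$. Then, with probability at least $1-n^{-10}$, every cut retains at least half of its capacity.
\end{enumerate}

\begin{lemma}\label{lem:crude}
Let $\kappa=\lceil\log_2n\rceil^5$. In expected time $O(m'\log^2n)$ one can compute a flow that, with probability at least $1-n^{-7}$, has divergence $b$ and congestion at most $16\kappa\omega$.
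\end{lemma}
\begin{proof}
Multiply the capacities of the tree $\mathcal T$ from (A) by $\kappa$. An edge $e\notin\mathcal T$ then has $c_er_e\le\mathrm{st}_e/\kappa$. We apply (B) with $q_e=1$ on $\mathcal T$ and
\[
q_e=\min\big(1,\,C(1+\mathrm{st}_e)(\log_2n)/\kappa\big)\qquad\text{for } e\notin\mathcal T .
\]
The resulting subgraph $H$ has capacities $c^H_e\le\kappa c_e$, and the expected number of its edges outside $\mathcal T$ is $O(m'/\log^2n)$. If (B) succeeds, then $\opt(b)\le2\omega$ in $H$.

Apply Lemma~\ref{lem:portal} to the graph $\mathcal T$, arbitrarily rooted and with capacities $c^H$. For $Y$ we take the ends of the edges of $H$ outside $\mathcal T$. In the resulting forest $F'$, no set $S'_g$ meets $Y$, and hence $c^H(\partial S'_g)\le2c^H_g$ in $H$.

Contract the trees of $F'$, adding the demands within each tree. This does not increase $\opt$, and it leaves $O(|Y|)$ edges. Corollary~\ref{cor:three} routes the contracted demand with congestion at most $6\omega$, in expected time $O(m'\log n)$. We place this flow $f'$ on the corresponding edges of $H$, dividing it among parallel edges in proportion to their capacities.

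The demand $b-\dv f'$ sums to zero on each tree of $F'$, and we route it along $F'$. The flow on $g\in F'$ is
\[
|(b-\dv f')(S'_g)|\le(2\omega+6\omega)\,c^H(\partial S'_g)\le16\omega c^H_g .
\]
Since $c^H\le\kappa c$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:flow}
Let $1/n\le\eps<1$. In expected time
\[
O\big((m\log\log n+\eps^{-2}m+\eps^{-4}n)\log^2n\big)
\]
one can compute, with probability at least $1-1/n$, a feasible $s$--$t$ flow of value at least $(1-\eps)\OPT$.
\end{theorem}
\begin{proof}
We may assume that $n$ is larger than a fixed constant. Put $\delta=\eps/5$. Delete the edges of capacity less than $\delta\lambda/m$, and keep the component that contains $s$ and $t$. The new optimum $\OPT'$ is at least $(1-\delta)\OPT$, and the ratio of capacities is now $n^{O(1)}$.

Apply Theorem~\ref{thm:cut} $O(\log n)$ times with accuracy $\delta$. Let $\Phi$ be the smallest cut capacity found, divided by $1+\delta$. With probability at least $1-n^{-2}$, we have $\OPT'/(1+\delta)\le\Phi\le\OPT'$. The demand $b=\Phi(\mathbf 1_{\{s\}}-\mathbf 1_{\{t\}})$ then satisfies $\opt(b)\le1$. We route it in three stages.
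\begin{enumerate}
\item Lemma~\ref{lem:flow} gives a flow of congestion at most $1$ whose residual has norm at most $\delta$.
\item Next, $\lceil\log_2(16\kappa)\rceil=O(\log\log n)$ halving steps add congestion at most $2\delta$ and reduce the norm of the residual to at most $\delta/(16\kappa)$.
\item Lemma~\ref{lem:crude} routes what is left with congestion at most $\delta$.
\end{enumerate}
The sum of these flows, divided by $1+3\delta$, is a feasible $s$--$t$ flow. Its value is at least
\[
\frac{1-\delta}{(1+\delta)(1+3\delta)}\,\OPT\ge(1-5\delta)\OPT=(1-\eps)\OPT .
\]
Adding the costs and the failure probabilities of the stages gives the stated bounds.
\end{proof}

\begin{remark}
We do not obtain linear time. In Theorem~\ref{thm:cut}, the factor $\log n$ arises twice: all edges are scanned on each level of the setup, and the weights of the smoother have to range over a polynomial interval. Whether both occurrences can be avoided, and whether the flow can be computed as fast as the cut, is not decided by our analysis.
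\end{remark}

\end{document}
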